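\documentclass[a4paper,12pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\E}{{\bf E}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\title{Local complexity of group actions and critical regularity on all compact manifolds\footnote{AMS: 37C85, 57S05, 37B40, 68Q30.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The critical regularity of a group on a manifold is the supremum of the degrees of smoothness of its faithful actions. We show that it can be prescribed on all compact manifolds at once. For each real $r\geq 1$ there is a finitely generated group which acts faithfully by $C^r$ diffeomorphisms on every manifold, and has no faithful $C^s$ action with $s>r$ on any compact manifold, of any dimension. More generally, every nonempty initial segment of $\{0\}\cup[1,\infty]$ occurs in this way. Hence finitely generated subgroups always distinguish diffeomorphism groups of different regularities, and some finitely generated group acts faithfully on the interval in every class $C^k$ but not in class $C^\infty$. Both facts answer questions of Kim and Koberda. The main tool is an inequality between a local and a global indicator of complexity: the number of commuting copies of a suitable group which move one point is bounded by the logarithm of the number of distinguishable orbits. In class $C^\infty$ the obstruction is the algorithmic information content of the relations of the group.
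\end{abstract}

\tableofcontents

\section{Introduction}

The algebraic structure of a diffeomorphism group reflects the smoothness of its elements. By a theorem of Filipkiewicz \cite{Fi}, the abstract group $\Diff^k(M)$ determines both $k$ and $M$, and much is known about homomorphisms between such groups (\cite{Hu}, \cite{CM}). These results use the whole uncountable group. It is harder to see what remains in a finitely generated subgroup.

For the interval and the circle, Kim and Koberda \cite{KK1} found, for each real $r\geq1$, finitely generated groups of $C^r$ diffeomorphisms with no faithful $C^s$ action on these manifolds for $s>r$. They also found groups which act in every class below $r$ but not in class $r$. Mann and Wolff \cite{MW} gave another approach, through rigidity, and pointed to higher dimension as a challenging problem. Recently Escayola and Nyberg-Brodda \cite{EN} obtained groups of any prescribed critical regularity on the sphere $S^n$ and on the real projective space of dimension $n$.

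In these theorems the dimension is chosen first and the group afterwards. They leave open the possibility that a group gains derivatives when it is allowed to act on a manifold of larger dimension. We consider the following two questions of Kim and Koberda. The subscripts denote compactly supported diffeomorphisms isotopic to the identity.
\begin{itemize}
\item If $p\neq q$, do finitely generated subgroups distinguish $\Diff^p_c(M)_0$ from $\Diff^q_c(M)_0$, and more generally from $\Diff^q_c(N)_0$ for another manifold $N$? (See Question 3.4 in the arXiv version of \cite{KK2}. The question also covers $p=q$ and $M\neq N$, which is not treated here.)
\item Is there a finitely generated group which acts faithfully on the interval, or on the circle, in class $C^k$ for every finite $k$ but not in class $C^\infty$? (See \cite{KK1}, Question 7.1(2).)
\end{itemize}

Our main result (Theorem \ref{main}) gives a positive answer to both.

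\begin{quote}
\em For each nonempty initial segment ${\cal R}$ of $\{0\}\cup[1,\infty]$ there is a finitely generated group $\Gamma$ such that, for every compact manifold $M$ of positive dimension, $\Gamma$ embeds in $\Diff^s(M)$ if and only if $s\in{\cal R}$.
\end{quote}

The method is suggested by Galatolo's work on weakly chaotic systems \cite{Ga}. He proves that for a constructive map a local quantity, the information carried by one orbit, is bounded by a global one, the logarithm of the number of distinguishable orbits. The comparison remains meaningful when this number grows less than exponentially. He also shows that without constructivity an orbit can reveal information hidden in the map itself, such as the digits of a rotation angle.

We use both ideas. The first has a counterpart for groups (Theorem \ref{locglob}). Suppose that many commuting copies of a suitable group act on $M$. Then the number of copies which move a given point is at most a constant times a global complexity. For $2^m$ copies the global complexity will be $O(m)$, whatever the dimension. So most copies move only a thin set, and a very smooth map which moves only a thin set is very close to the identity. The second idea settles the class $C^\infty$: we hide a random sequence in a generator, so that orbits reveal it faster than a $C^\infty$ map can supply information.

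In Section 2 we fix the notation and recall some facts on smooth maps and algorithmic information.

In Section 3 we define the local complexity, and show that it forces the derivatives of a random product to grow.

In Section 4 we define the global complexity and prove that it bounds the local one.

In Section 5 we explain how a sequence of maps can be stored in a single generator.

In Section 6 we construct the groups of finite critical regularity.

In Section 7 we treat the two ends of the scale and deduce the main theorem.

\section{Smoothness and information}

For finite $s\geq1$, a map is $C^s$ if it is $C^{\lfloor s\rfloor}$ and, when $s$ is not an integer, its derivatives of order $\lfloor s\rfloor$ are H\"older with exponent $s-\lfloor s\rfloor$. We write $\Diff^0$ for the group of homeomorphisms, and ``smooth'' means $C^\infty$. A homeomorphism of $\R$ is {\em supported} in an open interval if it is the identity outside a compact subset of it. We put $[a,b]=aba^{-1}b^{-1}$. The length of a string, and the word length in a finitely generated group, are denoted by $|\cdot|$.

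From now on $M$ is a compact smooth manifold of dimension $n\geq1$, possibly disconnected or with boundary. We embed it in some $\R^D$ and give it the induced Riemannian metric. The distance $d$ is the minimum of $1$ and the Riemannian distance; it is comparable to the Euclidean one. For $f\in\Diff^1(M)$ put
$$L(f)=\max\{\sup\|Df\|,\ \sup\|Df^{-1}\|\},\qquad \Delta f=f-\id:M\to\R^D .$$
Both $f$ and $f^{-1}$ are $L(f)$-Lipschitz.

The $C^s$ norm $\|\cdot\|_s$ is computed in a fixed finite family of charts, modelled on closed balls or half balls, such that each small enough ball of $M$ lies in one chart. The uniform norm is $\|\cdot\|_0$. The letter $C$ denotes constants which may change from line to line and may depend on the group and on its action.

For a fixed $C^s$ map $f$, with $1\leq s<\infty$, one has $\|f\circ g\|_s\leq C_f(1+\|g\|_1^s+\|g\|_s)$ (\cite{Ho}, Appendix A). By induction, if $\Gamma$ is finitely generated and $\rho:\Gamma\to\Diff^s(M)$ is a homomorphism, then
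\begin{equation}\label{norm}
\|\Delta\rho(g)\|_s\leq e^{C|g|},\qquad L(\rho(g))\leq e^{C|g|}.
\end{equation}

\begin{lemma}\label{flat}
Let $1<s<\infty$ and let $F:M\to\R^D$ be $C^s$. If every ball of radius $\delta$ meets the zero set of $F$ in a set of positive volume, then $\|F\|_1\leq C\|F\|_s\,\delta^{s-1}$, where $C$ depends only on $M$ and $s$.
\end{lemma}

{\em Proof.} We may suppose that $\delta$ is small. The derivative of a $C^1$ function vanishes at almost every point of its zero set. By iteration, all derivatives of $F$ of order at most $\lfloor s\rfloor$ vanish at almost every zero of $F$. Each $x\in M$ is within $\delta$ of such a zero, in a common convex chart. Taylor's formula at that zero bounds $|F(x)|$ and $\|DF(x)\|$ as required. $\Box$

\medskip

The algorithmic information content $AIC$ of a binary string is the least length of a program which prints it on a fixed universal machine. There are fewer than $2^{N/2+1}$ programs of length less than $N/2$. By the Borel--Cantelli lemma, almost every binary sequence $\beta$ therefore satisfies
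\begin{equation}\label{random}
AIC(\beta_1\dots\beta_N)\geq N/2\quad\mbox{for all large }N.
\end{equation}

\section{Local complexity}

In this section and the next one, $\Gamma$ is a group of increasing homeomorphisms of $\R$ and $\rho:\Gamma\to\Diff^1(M)$ is any homomorphism. For $y\in M$ we write $g\cdot y$ for $\rho(g)(y)$. The word ``supported'' always refers to the action on $\R$.

We start with a counting lemma. It is a version of the fooling set argument by which two parties cannot test their strings for equality with short messages (see \cite{KN}).

\begin{lemma}\label{fool}
Let $a,b\in\Gamma$, $y\in M$ and $\delta>0$. There is $C$ with the following property. Let $R\geq1$, and let $G\subset\Gamma$ consist of more than $CR^{28n}$ elements, each with $L(\rho(g))\leq R$. Then there are distinct $g,h\in G$ such that $k=g^{-1}h$ satisfies
$$d([a,kbk^{-1}]\cdot y,\ [a,b]\cdot y)<\delta .$$
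\end{lemma}

{\em Proof.} Put $y_0=y$, $y_1=b^{-1}\cdot y_0$, $y_2=a^{-1}\cdot y_1$ and $y_3=b\cdot y_2$. Suppose that $d(g\cdot y_j,h\cdot y_j)\leq\eta/R$ for $j=0,\dots,3$. Then $k$ and $k^{-1}$ move each $y_j$ by at most $\eta$, and they are $R^2$-Lipschitz.

Apply $k^{-1},b^{-1},k,a^{-1},k^{-1},b,k,a$ to $y$ in this order, and compare with the result of omitting the letters $k^{\pm1}$. The first letter creates an error at most $\eta$. Each later $k^{\pm1}$ multiplies the error by at most $R^2$ and adds at most $\eta$. The other letters multiply it by a constant. So the final error is at most $C'R^6\eta$.

Take $\eta=\delta/(2C'R^6)$ and divide $M$ into $O(R^{7n})$ sets of diameter at most $\eta/R$. There are $O(R^{28n})$ possibilities for the sets containing $g\cdot y_0,\dots,g\cdot y_3$, and the pigeonhole principle applies. $\Box$

\begin{corollary}\label{gap}
Let $x_0,x_1\in\Gamma$ map an open interval $J$ to disjoint subintervals of $J$, and let $a,b\in\Gamma$ be supported in $J$. If $\rho([a,b])\neq\id$, then $\max_i L(\rho(x_i))\geq 2^{1/(28n)}$.
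\end{corollary}

{\em Proof.} Choose $y$ with $\delta=d(y,[a,b]\cdot y)>0$. The $2^t$ positive words of length $t$ in $x_0,x_1$ send $J$ to disjoint intervals. If $g,h$ are two of them, $k=g^{-1}h$ moves $J$ off itself, so $[a,kbk^{-1}]=\id$. Lemma \ref{fool} gives $2^t\leq C\max_iL(\rho(x_i))^{28nt}$ for all $t$. $\Box$

\medskip

We shall repeat this argument on many intervals at the same time, with random words. Their letters must contract an interval and also have zero mean in the abelianization. Put $I=(0,1)$.

\begin{lemma}\label{letters}
There are an open interval $K\subset I$ and a family $S=(\sigma^{i,j})$, with $i\in\{0,1\}$ and $1\leq j\leq5$, of smooth diffeomorphisms supported in $I$, such that:

(1) for each $j$, the intervals $\sigma^{0,j}K$ and $\sigma^{1,j}K$ are disjoint and contained in $K$;

(2) the product of the ten elements of $S$ lies in $[E,E]$, where $E=\langle S\rangle$.
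\end{lemma}

{\em Proof.} After an affine change of coordinates we may work in $(-50,50)$ instead of $I$. Let $K=(-1,1)$. Choose smooth diffeomorphisms $f$, supported in $(-11,11)$ and equal to $x/2$ on $[-10,10]$, and $g$, supported in $(-50,50)$ and equal to $x+\frac12$ on $[-40,40]$.

Since $g^{44}f^{-4}g^{-44}$ is supported in $(11,33)$, the map $z_0=[f^4,g^{44}]$ equals $x/16$ on $[-10,10]$. Put $z_1=gz_0g^{-1}$. Then $z_0$ and $z_1$ send $(-2,2)$ into $(-\frac18,\frac18)$ and $(\frac14,\frac34)$ respectively.

Let $h_1,\dots,h_5$ be $\id,f,f^{-1},g,g^{-1}$, and put $\sigma^{i,j}=z_ih_j$. Since $h_jK\subset(-2,2)$, property (1) holds. The family generates $E=\langle f,g\rangle$, and (2) holds because $z_0,z_1\in[E,E]$. $\Box$

\medskip

We fix $K,S,E$ for the rest of the paper, and {\em suppose that $\Gamma$ contains $E$}. Let $\Gamma_K$ be the subgroup of elements of $\Gamma$ supported in $K$.

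\begin{definition}
A {\em commutator flow} is a homomorphism $\Q\to\Gamma$ each of whose values is the commutator of two elements of $\Gamma_K$. We denote by $\Lambda$ the normal subgroup of $\Gamma_K$ generated by the values of all commutator flows.
\end{definition}

A conjugate of a commutator flow by an element of $\Gamma_K$ is again one, so these values generate $\Lambda$ as a group. For $\gamma\in\Gamma$, let $U_\gamma$ be the open set of points of $M$ moved by some element of $\gamma\Lambda\gamma^{-1}$. Thus $U_{g\gamma}=g\cdot U_\gamma$, and $U_\gamma$ depends only on the restriction of $\gamma$ to $I$.

\begin{definition}
A finite set $A\subset\Gamma$ is {\em spread} if the intervals $\gamma I$, $\gamma\in A$, are pairwise disjoint. The {\em local complexity} of $y\in M$ with respect to $A$ is
$$\loc(y,A)=\#\{\gamma\in A:\ y\in U_\gamma\}.$$
\end{definition}

For the original action on the line the local complexity is at most $1$, and for the diagonal action on a product of $n$ lines it is at most $n$. For a general action nothing prevents it, a priori, from being $\#A$.

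Let $\{\gamma_1,\dots,\gamma_m\}$ be spread. Choose letters $\sigma_{i,t}\in S$, for $1\leq i\leq m$ and $t\geq1$, independently and uniformly. For a vector $v=(v_1,\dots,v_m)$ of positive integers put
\begin{equation}\label{walk}
W_v=\prod_{i=1}^m\gamma_i\,\sigma_{i,v_i}\cdots\sigma_{i,1}\,\gamma_i^{-1},\qquad
\ell(t)=\E\log L(\rho(W_{(t,\dots,t)})),
\end{equation}
where $\E$ is the expectation. The $m$ factors commute, since their supports are disjoint.

\begin{proposition}\label{lower}
If $U_{\gamma_1},\dots,U_{\gamma_m}$ have a common point $y$, then
$$\liminf_{t\to\infty}\frac{\ell(t)}{t}\geq\kappa m,\qquad\mbox{where }\kappa=\frac{\log2}{56n}.$$
\end{proposition}

{\em Proof.} For each $i$, the conjugate by $\gamma_i$ of some commutator flow moves $y$. The orbit of $y$ under this flow is infinite, because $\Q$ has no proper subgroup of finite index. We choose values $c_1,\dots,c_m$ of these flows one after another. Writing $c_V=\prod_{i\in V}c_i$, we require
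$$c_i\cdot y\notin\{c_V^{-1}\cdot y:\ V\subset\{1,\dots,i-1\}\}.$$
Then $c_V\cdot y\neq y$ for every nonempty $V$. Write $c_i=[a_i,b_i]$ with $a_i,b_i\in\Gamma$ supported in $\gamma_iK$, and put $a=\prod a_i$, $b=\prod b_i$. Then $[a,b]=\prod c_i$, and
$$\delta=\min_{V\neq\emptyset}d([a,b]c_V^{-1}\cdot y,\ [a,b]\cdot y)>0 .$$

Each letter has two upper indices, as in Lemma \ref{letters}. Given $t$, fix the second indices of the $mt$ letters of $W_{(t,\dots,t)}$ so that the conditional expectation of $\log L(\rho(W_{(t,\dots,t)}))$ is at most $\ell(t)$. By Markov's inequality, at least half of the $2^{mt}$ choices of the first indices give an element with $L\leq e^{2\ell(t)}$.

Let $g,h$ come from two different such choices. Write $k=g^{-1}h=\prod k_i$, with $k_i$ supported in $\gamma_iI$. Let $V\neq\emptyset$ be the set of those $i$ for which the two words differ. If $i\notin V$, then $k_i=\id$. If $i\in V$, Lemma \ref{letters}(1), applied at the leftmost place where the words differ, shows that $k_i$ moves $\gamma_iK$ off itself. Hence $g\neq h$ and
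$$[a,kbk^{-1}]=\prod_{i\notin V}c_i=[a,b]c_V^{-1}.$$
By Lemma \ref{fool}, $2^{mt-1}\leq Ce^{56n\ell(t)}$, with $C$ independent of $t$. $\Box$

\section{Global complexity}

Let $X\subset\R^D\times\R^D$ be the unit tangent bundle of $M$. For $\xi\in X$ put
$$g\cdot\xi=\frac{D\rho(g)\xi}{|D\rho(g)\xi|},\qquad c(g,\xi)=\log|D\rho(g)\xi| .$$
Then $c(gh,\xi)=c(g,h\cdot\xi)+c(h,\xi)$ and $\max_\xi|c(g,\xi)|=\log L(\rho(g))$.

\begin{definition}
For a finite set $A\subset\Gamma$, let $N(A,\epsilon)$ be the least cardinality of a cover of $X$ by sets $Y$ such that $\gamma^{-1}\cdot Y$ has diameter at most $\epsilon$ for all $\gamma\in A$. We call $\log N(A,\epsilon)$ the {\em global complexity} of $A$ at scale $\epsilon$.
\end{definition}

When $A$ consists of consecutive powers of one map, the growth of this quantity gives the generalized topological entropy of \cite{Ga} for the induced map on $X$.

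We now bound $\ell(t)$ from above. The first step resembles the decomposition into forward and backward martingales of Lyons and Zheng \cite{LZ}.

\begin{lemma}\label{split}
There are continuous functions $\Phi:X\to\R$ and $P,Q:S\times X\to\R$ such that $\sum_{\sigma}P(\sigma,\xi)=\sum_\sigma Q(\sigma,\xi)=0$ for all $\xi$, and the cocycle $c'(g,\xi)=c(g,\xi)-\Phi(g\cdot\xi)+\Phi(\xi)$ satisfies
$$c'(\sigma,\xi)=P(\sigma,\xi)+Q(\sigma,\sigma\cdot\xi)\qquad(\sigma\in S).$$
\end{lemma}

{\em Proof.} Let ${\cal B}$ be the space of functions $\sum_{\sigma\in S}(\Phi_\sigma\circ\sigma-\Phi_\sigma)$, with $\Phi_\sigma\in C(X)$. The elements $g$ such that $\Psi\circ g-\Psi\in{\cal B}$ for all $\Psi\in C(X)$ form a group. It contains $S$, hence $E$. So $g\mapsto c(g,\cdot)$ induces a homomorphism $E\to C(X)/{\cal B}$. By Lemma \ref{letters}(2), there are continuous $\Phi_\sigma$ with
$$\sum_\sigma c(\sigma,\cdot)=\sum_\sigma(\Phi_\sigma\circ\sigma-\Phi_\sigma).$$
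Let $\Phi$ be the mean of the $\Phi_\sigma$, and put
$$P(\sigma,\xi)=c(\sigma,\xi)-\Phi_\sigma(\sigma\cdot\xi)+\Phi(\xi),\qquad Q(\sigma,\xi)=\Phi_\sigma(\xi)-\Phi(\xi).$$
The three identities follow by substitution. $\Box$

\begin{proposition}\label{upper}
In the notation of (\ref{walk}), $\limsup_{t\to\infty}\ell(t)/t\leq Z(P)+Z(Q)$, where
$$Z(P)=\E\max_{\eta\in X}\Big|\sum_{i=1}^mP(\sigma_{i,1},\gamma_i^{-1}\cdot\eta)\Big|$$
and $Z(Q)$ is defined in the same way.
\end{proposition}

{\em Proof.} In this proof the implied constants may depend on $\gamma_1,\dots,\gamma_m$, but not on the letters, on $\xi$, on $v$, or on the integers $t$ and $B$. Fix the letters and $\xi\in X$. Put $\xi_v=W_v\cdot\xi$ and
$$\varphi(v)=c(W_v,\xi),\qquad\varphi_i(v)=c'(\gamma_i^{-1}W_v,\xi),$$
$$P_i(v)=P(\sigma_{i,v_i+1},\gamma_i^{-1}\cdot\xi_v),\qquad Q_i(v)=Q(\sigma_{i,v_i},\gamma_i^{-1}\cdot\xi_v).$$
The functions $\varphi-\varphi_i$, $P_i$ and $Q_i$ are bounded. Let $e_1,\dots,e_m$ be the coordinate vectors. Since $\gamma_i^{-1}W_{v+e_i}=\sigma_{i,v_i+1}\gamma_i^{-1}W_v$, Lemma \ref{split} gives
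$$\varphi_i(v+e_i)-\varphi_i(v)=P_i(v)+Q_i(v+e_i).$$

For a function $\psi$, let $\bar\psi(v)$ be its mean over the box $v+\{0,\dots,B-1\}^m$. If $\psi$ is bounded, then $\bar\psi(v+e_j)-\bar\psi(v)=O(1/B)$ for each $j$. Therefore
$$\bar\varphi(v+e_i)-\bar\varphi(v)=\bar P_i(v)+\bar Q_i(v)+O(1/B).$$
Put ${\bf 1}=(1,\dots,1)$. Going from $v$ to $v+{\bf 1}$ one coordinate at a time, we obtain
$$\bar\varphi(v+{\bf 1})-\bar\varphi(v)=\sum_i\bar P_i(v)+\sum_i\bar Q_i(v)+O(1/B).$$
Since $\varphi$ has bounded increments, $\varphi-\bar\varphi=O(B)$. Summing along the diagonal gives
$$\varphi(t{\bf 1})=\sum_{j=1}^{t-1}\Big(\sum_i\bar P_i(j{\bf 1})+\sum_i\bar Q_i(j{\bf 1})\Big)+O(t/B+B).$$

For each $v$ we have $|\sum_iP_i(v)|\leq\max_\eta|\sum_iP(\sigma_{i,v_i+1},\gamma_i^{-1}\cdot\eta)|$. This bound does not depend on $\xi$, and its expectation is $Z(P)$. The same applies to $Q$. We take first the maximum over $\xi$ and then the expectation, and find
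$$\ell(t)\leq t\,(Z(P)+Z(Q))+O(t/B+B).$$
Now let $t\to\infty$ and then $B\to\infty$. $\Box$

\begin{theorem}[Local and global complexity]\label{locglob}
For each homomorphism $\rho:\Gamma\to\Diff^1(M)$ there are $\epsilon>0$ and $C$ such that, for every spread set $A$ and every $y\in M$,
$$\loc(y,A)\leq C\log(2N(A,\epsilon)).$$
\end{theorem}

{\em Proof.} Choose $\epsilon$ so that all the functions $P(\sigma,\cdot)$ and $Q(\sigma,\cdot)$ oscillate by at most $\kappa/4$ on sets of diameter at most $\epsilon$. Let $\gamma_1,\dots,\gamma_m$ be the elements of $A$ with $y\in U_{\gamma_i}$, and put $N=N(A,\epsilon)$.

Choose a point in each set of a cover which realizes $N$. Restricting the maximum in $Z(P)$ to these points changes it by at most $\kappa m/4$. At each of them we have a sum of $m$ independent bounded variables of mean zero. Hoeffding's bound on exponential moments shows that the expected maximum of the moduli of these $N$ sums is at most $\|P\|_0\sqrt{2m\log(2N)}$. The same holds for $Q$. By Propositions \ref{lower} and \ref{upper},
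$$\kappa m\leq\frac{\kappa m}2+(\|P\|_0+\|Q\|_0)\sqrt{2m\log(2N)}.$$
Since $P$ and $Q$ do not depend on $A$ or $y$, the statement follows. $\Box$

\medskip

Fix smooth compactly supported diffeomorphisms $\zeta_0,\zeta_1$ of $\R$ with $\zeta_i(x)=(x+i)/2$ on $[0,1]$. For a binary string $w=w_1\dots w_m$ put $\zeta_w=\zeta_{w_1}\cdots\zeta_{w_m}$. Then $I_w=\zeta_wI$ is the dyadic interval with address $w$, and $A_m=\{\zeta_w:|w|=m\}$ is spread.

\begin{corollary}\label{mult}
Let $\Gamma$ be finitely generated and contain $E,\zeta_0,\zeta_1$.

(1) If the action is $C^s$ for some $s>1$, there is $C$ such that $\loc(y,A)\leq C(1+\max_{\gamma\in A}|\gamma|)$ for all $y$ and all spread $A$.

(2) If the action is $C^1$, then $\max_y\loc(y,A_m)=o(2^m)$.
\end{corollary}

{\em Proof.} It is enough to prove these bounds for $\log N(A,\epsilon)$, with $\epsilon$ fixed.

(1) We may suppose $s<2$. By (\ref{norm}), $\gamma^{-1}$ acts on $X$ as a H\"older map with exponent $s-1$ and constant $e^{C(1+|\gamma|)}$. So any cover by sets of diameter $\exp(-C'(1+\max|\gamma|))$ is admissible, for a suitable $C'$. Since $X$ is a compact manifold, the bound follows.

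(2) Fix $j\geq1$. Call $Y\subset X$ {\em good} if $\zeta_w^{-1}\cdot Y$ has diameter at most $\epsilon$ whenever $|w|=j$. On a single fibre of $X\to M$ these maps are $e^{Cj}$-Lipschitz. So the fibre is covered by at most $e^{Cj}$ compact sets whose images have diameter at most $\epsilon/2$, where $C$ does not depend on $j$. Small neighbourhoods of these sets in $X$ are good. By compactness there is $\eta_j>0$ such that the part of $X$ above any set of diameter at most $\eta_j$ is covered by at most $e^{Cj}$ good sets.

For $m>j$, cover $M$ by at most $C_je^{Cm}$ sets whose images under all $\zeta_v^{-1}$, $|v|=m-j$, have diameter at most $\eta_j$. Above each of these sets, pull back the cover by good sets for each $v$, and take the common refinement. Since $\zeta_{vw}^{-1}=\zeta_w^{-1}\zeta_v^{-1}$, we get
$$\log N(A_m,\epsilon)\leq\log C_j+Cm+Cj\,2^{m-j}.$$
Divide by $2^m$, and let $m\to\infty$ and then $j\to\infty$. $\Box$

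\section{Storing maps in a generator}

A sequence of diffeomorphisms which tends quickly to the identity can be placed on disjoint intervals, as parts of a single map, and recovered by commutators. This device comes from the study of distortion (\cite{CF}, \cite{Av}). Hurtado \cite{Hu} used distortion results of this kind to control the norms of the images under a homomorphism. We need a version with short addresses.

If $g$ is supported in $I$, put $g_w=\zeta_wg\zeta_w^{-1}$. This is the affine copy of $g$ on $I_w$. We have $(g_w)_v=g_{vw}$ and, for the usual $C^r$ norm on $\R$ with $r\geq1$,
\begin{equation}\label{scale}
\|g_w-\id\|_r\leq2^{(r-1)|w|}\|g-\id\|_r .
\end{equation}
Let $p=001$ and $p'=101$. Fix a smooth diffeomorphism $\tau$, supported in $I$ and equal to $x+\frac12$ on $I_p$, so that $\tau I_p=I_{p'}$. Put
$$\widehat g=[g_p,\tau]=g_p\,(g^{-1})_{p'} .$$
The two factors commute, so $(\widehat g\,)^k=\widehat{g^k}$.

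\begin{lemma}\label{store}
Let $g^{(1)},g^{(2)},\dots$ be smooth diffeomorphisms supported in $I$. There is a homeomorphism $T$ of $\R$, equal to the identity outside $I$, such that:

(1) in the group $\langle\zeta_0,\zeta_1,\tau,T\rangle$, the element $\widehat{g^{(j)}}$ has length $O(\log(j+1))$, and each of its powers is a commutator;

(2) $T$ is a $C^r$ diffeomorphism for each $r\geq1$ such that $\sum_jj^{2r}\|g^{(j)}-\id\|_r<\infty$.
\end{lemma}

{\em Proof.} Let $w(j)$ consist of $\lfloor\log_2j\rfloor$ zeros followed by the binary expansion of $j$. None of these strings is a prefix of another, so the intervals $I_{w(j)}$ are disjoint. Also $|w(j)|\leq2\log_2j+1$. Let $T$ be $(g^{(j)})_{w(j)p}$ on $I_{w(j)}$, and the identity elsewhere.

The map $T_j=\zeta_{w(j)}^{-1}T\zeta_{w(j)}$ agrees with $(g^{(j)})_p$ on $I$. Since $\tau$ is supported in $I$, the commutator $[T_j^k,\tau]$ is the $k$-th power of $\widehat{g^{(j)}}$. This proves (1).

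Under the assumption of (2), the series $T-\id=\sum_j((g^{(j)})_{w(j)p}-\id)$ converges in $C^r$, by (\ref{scale}). At each point at most one term has nonzero derivative, so $T'>0$. $\Box$

\medskip

A first application provides commutator flows.

\begin{lemma}\label{flows}
There are a finitely generated group $H$ of smooth diffeomorphisms supported in $K$, flows $\theta_0^t,\theta_1^t$ of smooth vector fields with compact support in $K$, and an open interval $J\subset K$, such that:

(1) for rational $t$, each $\theta_i^t$ is the commutator of two elements of $H$;

(2) $\theta_0^1J$ and $\theta_1^1J$ are disjoint subintervals of $J$;

(3) $H$ contains elements $a,b$ supported in $J$ with $[a,b]\neq\id$.
\end{lemma}

{\em Proof.} Take smooth flows $\phi_0^t,\phi_1^t$, with compact support in $I$, whose time one maps send an open interval $J'\subset I$ to disjoint subintervals of $J'$. Apply Lemma \ref{store} to the sequence
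$$\phi_0^{1/1!},\ \phi_1^{1/1!},\ \phi_0^{1/2!},\ \phi_1^{1/2!},\ \dots$$
Since $\|\phi_i^t-\id\|_r\leq C_r|t|$ for $|t|\leq1$, the resulting group is smooth. The flows $\theta_i^t=\widehat{\phi_i^t}$ and the interval $J=\zeta_pJ'$ satisfy (1) and (2). Add two smooth generators $a,b$ as in (3). Finally conjugate everything by an increasing affine map which carries the supports of all the generators into $K$. $\Box$

\medskip

We fix these objects and put $\Gamma_*=\langle E,H,\zeta_0,\zeta_1,\tau\rangle$. This is a finitely generated group of smooth compactly supported diffeomorphisms of $\R$. In any group containing $\Gamma_*$, the rational times of $\theta_0$ and $\theta_1$ form commutator flows.

\section{Complexity and finite regularity}

Fix a real number $r\geq1$ and a sign $\pm$. If the sign is negative we suppose $r>1$. Put
$$\nu=\lceil r\rceil+1,\qquad q_m=\big\lceil2^{(r-1)m^2\pm m^{3/2}}\big\rceil .$$
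Choose $x_*\in K$ at which the vector field of $\theta_0$ does not vanish. Let $u_m$ be a string of length $m^2+m$ such that $x_*$ lies in the closure of $I_{u_m}$. We only consider $m$ so large that $m>\nu$ and $I_{u_m}\subset K$. Define
$${\cal E}_m=\{\theta_0^{2^{-j}}:\ \nu m\leq j\leq m^2\}\ \cup\ \{(\theta_i^{1/q_m})_{u_m}:\ i=0,1\}.$$

Identify the strings of length $m$ with the integers $0,\dots,2^m-1$. Let ${\cal V}_m$ be the family of nonempty residue classes in this set, modulo primes not larger than $m^3$. It has at most $m^6$ members. List the maps
$$\prod_{v\in V}g_v\qquad(g\in{\cal E}_m,\ V\in{\cal V}_m)$$
in order of increasing $m$, and let $T$ be given by Lemma \ref{store} for this sequence.

\begin{definition}
$\Gamma_r^{\pm}$ is the group generated by $\Gamma_*$ and $T$.
\end{definition}

The entries of level $m$ have index $O(m^9)$. Writing $g[v]=\widehat{g_v}=g_{pv}(g^{-1})_{p'v}$, we therefore have
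\begin{equation}\label{short}
\Big|\prod_{v\in V}g[v]\Big|\leq C\log m\qquad(g\in{\cal E}_m,\ V\in{\cal V}_m).
\end{equation}

\begin{proposition}\label{exists}
The elements of $\Gamma_r^+$ are $C^r$ diffeomorphisms. Those of $\Gamma_r^-$ are $C^{s}$ diffeomorphisms for all $1\leq s<r$.
\end{proposition}

{\em Proof.} Let $1\leq s\leq r$. By (\ref{scale}) and the triangle inequality, the $C^s$ distance from $\prod_{v\in V}g_v$ to the identity is at most $2^{sm}\|g-\id\|_s$. For $g=\theta_0^{2^{-j}}$ this is $O(2^{-m})$. For the other two elements of ${\cal E}_m$ it is at most
$$C\,2^{sm+(s-1)(m^2+m)}/q_m\leq2^{(s-r)m^2\mp m^{3/2}+O(m)}.$$
In the stated cases these bounds decay faster than any power of $m$, so Lemma \ref{store}(2) applies. $\Box$

\medskip

The next proof ends by comparing the order of a root with the flatness of a map on a thin set, as Kim and Koberda do in dimension one (\cite{KK1}, Section 2). A volume estimate alone would give a thinness which deteriorates with $n$. We use it only at the coarse scale $2^{-m}$, in order to find an element which moves the points of $M$ by about $2^{-m^2}$ at most. This element then measures thinness at the fine scale, with no loss in the exponent.

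\begin{theorem}\label{finite}
Let $\rho:\Gamma_r^\pm\to\Diff^s(M)$ be a homomorphism, where $s>r$ for the positive sign and $s\geq r$ for the negative sign. Then $\rho([a,b])=\id$, where $a,b$ are as in Lemma \ref{flows}. In particular $\rho$ is not injective.
\end{theorem}

{\em Proof.} We may suppose $1<s<\infty$. Throughout, $m$ is large and the constants do not depend on $m$.

Since $I_{u_m}\subset K$, the rational times of $(\theta_i^t)_{u_m}$ form a commutator flow. So ${\cal E}_m\subset\Lambda$. Hence, for $g\in{\cal E}_m$ and $|v|=m$, the map $\rho(g[v])$ is the identity outside the open set
$$U(v)=U_{\zeta_{pv}}\cup U_{\zeta_{p'v}} .$$
By Corollary \ref{mult}(1), applied to $A_{m+3}$, each point of $M$ lies in at most $Cm$ of these sets.

\medskip
{\em Step 1: for all $g\in{\cal E}_m$ and $|v|=m$,}
\begin{equation}\label{poly}
\|\Delta\rho(g[v])\|_s\leq m^C .
\end{equation}
The union of the boundaries of the sets $U(v')$, $|v'|=m$, is closed and nowhere dense. Let $y,y'$ lie outside it. There are at most $Cm$ strings $v'\neq v$ such that $U(v')$ contains $y$ or $y'$. Each difference $v-v'$ has at most $m$ prime factors. For large $m$ there are more than $Cm^2$ primes below $m^3$, so one of them divides none of these differences.

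Let $V$ be the class of $v$ modulo this prime. For $v'\in V$, $v'\neq v$, the map $\rho(g[v'])$ is the identity near $y$ and near $y'$. Thus $\rho(g[v])$ coincides near both points with $\rho(\prod_{v'\in V}g[v'])$. By (\ref{norm}) and (\ref{short}), the $C^s$ norm of the latter map is at most $m^C$. This bounds the derivatives of $\rho(g[v])$ at $y$ and their H\"older quotients at $(y,y')$. By density (\ref{poly}) follows.

\medskip
{\em Step 2: choice of a coarse interval.} The volumes of the $2^m$ sets $U(v)$ add up to at most $Cm$. Fix $v$ such that $U(v)$ has volume at most $Cm2^{-m}$. Every ball of radius $2^{-m/(2n)}$ has larger volume. By Lemma \ref{flat} and (\ref{poly}),
\begin{equation}\label{close}
\|\Delta\rho(g[v])\|_1\leq m^C2^{-(s-1)m/(2n)}\leq m^{-3}\qquad(g\in{\cal E}_m).
\end{equation}

\medskip
{\em Step 3: an element with very small displacement.} Put $f_j=\rho(\theta_0^{2^{-j}}[v])$. Then $f_{j-1}=f_j^2$, so
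$$\Delta f_{j-1}=2\Delta f_j+\big((\Delta f_j)\circ f_j-\Delta f_j\big).$$
The last term is at most $C\|\Delta f_j\|_1\|\Delta f_j\|_0$ in modulus. By (\ref{close}),
$$\|\Delta f_{j-1}\|_0\geq(2-Cm^{-3})\|\Delta f_j\|_0\qquad(\nu m<j\leq m^2).$$
We multiply these inequalities and use $(1-Cm^{-3})^{m^2}\to1$. For $h=\theta_0^{2^{-m^2}}[v]$ we obtain
\begin{equation}\label{slow}
\max_y d(y,h\cdot y)\leq C\,2^{\nu m-m^2}.
\end{equation}

\medskip
{\em Step 4: thinness at the fine scale.} Put $w=pvu_m$, $w'=p'vu_m$ and $U=U_{\zeta_w}\cup U_{\zeta_{w'}}$. Choose $V\in{\cal V}_m$ containing $v$, and put
$$\tilde h=\prod_{v'\in V}\theta_0^{2^{-m^2}}[v'],\qquad
A=\{\tilde h^k\zeta_w,\ \tilde h^k\zeta_{w'}:\ 0\leq k\leq m^3\}.$$
The maps $\tilde h$ and $h$ agree on $I_{pv}\cup I_{p'v}$, which they preserve. So the two sets $U_\gamma$ corresponding to a given $k$ have union $h^k\cdot U$.

The set $A$ is spread. Indeed, the intervals $\gamma I$, $\gamma\in A$, are
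$$\zeta_{pv}\,\theta_0^{k2^{-m^2}}I_{u_m}\qquad\mbox{and}\qquad\zeta_{p'v}\,\theta_0^{-k2^{-m^2}}I_{u_m}.$$
For $x$ near $x_*$ and small $t$ we have $|\theta_0^t(x)-x|\geq|t|/C$. Since $I_{u_m}$ has length $2^{-m^2-m}$, it is moved off itself by $\theta_0^t$ whenever $2^{-m^2}\leq|t|\leq m^32^{-m^2}$. The intervals are therefore disjoint.

For $0\leq l\leq3\log_2m$, the element $\tilde h^{2^l}$ is one of those in (\ref{short}). Writing $k$ in base two gives $|\tilde h^k|\leq C\log^2m$ for $k\leq m^3$. So the elements of $A$ have length $O(m^2)$, and Corollary \ref{mult}(1) gives $\loc(y,A)\leq Cm^2<m^3$. It follows that for every $y\in M$ there is $k\leq m^3$ with $h^{-k}\cdot y\notin U$.

By (\ref{slow}), there is $\delta=Cm^32^{\nu m-m^2}$ such that each $h^{-k}$, $k\leq m^3$, moves points by less than $\delta/2$. In any ball of radius $\delta/2$, a subset of positive volume is sent outside $U$ by one and the same $h^{-k}$. Its image has positive volume and lies in the concentric ball of radius $\delta$. Thus every ball of radius $\delta$ meets $M\setminus U$ in a set of positive volume.

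\medskip
{\em Step 5: conclusion.} For $i=0,1$ consider
$$z_i=(\theta_i^{1/q_m})_{u_m}[v]=(\theta_i^{1/q_m})_w\,(\theta_i^{-1/q_m})_{w'} .$$
The map $\rho(z_i)$ is the identity outside $U$. By Lemma \ref{flat}, (\ref{poly}) and Step 4,
$$\|\Delta\rho(z_i)\|_1\leq m^C\delta^{s-1}\leq2^{-(s-1)m^2+O(m)}.$$
When $\|\Delta f\|_1$ is small we have $\log L(f)\leq C\|\Delta f\|_1$. Hence $x_i=z_i^{q_m}$ satisfies
$$\log L(\rho(x_i))\leq q_m\,2^{-(s-1)m^2+O(m)}.$$
By the choice of $q_m$, the right side tends to $0$ in both cases of the statement.

On $I_w$ the map $x_i$ is the copy of $\theta_i^1$. So $x_0$ and $x_1$ send $\zeta_wJ$ to disjoint subintervals of itself, and $a_w,b_w$ are supported in $\zeta_wJ$. For large $m$, Corollary \ref{gap} forces $\rho([a_w,b_w])=\id$. This commutator is conjugate to $[a,b]$. $\Box$

\section{The whole scale of regularities}

Two thresholds remain. The first separates continuous actions from differentiable ones. For it we use the following published results.
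\begin{itemize}
\item (Hyde and Lodha \cite{HL}.) There is a finitely generated infinite simple group $G$ of increasing homeomorphisms of $\R$.
\item (Thurston \cite{Th}.) Let a finitely generated group with no nonzero homomorphism to $\R$ act by $C^1$ diffeomorphisms on a connected manifold. If it fixes a point and acts trivially on the tangent space there, the action is trivial.
\end{itemize}

\begin{theorem}\label{zero}
There is a finitely generated group of compactly supported homeomorphisms of $\R$ which has no faithful $C^1$ action on any compact manifold.
\end{theorem}

{\em Proof.} Choose an open interval $J_0$, with closure in $K$, which $\theta=\theta_0^1$ moves off itself. Let $G$ act on $J_0$, identified with $\R$, and trivially elsewhere. Put $\Gamma=\langle\Gamma_*,G\rangle$. If $g,h\in G$, then $g$ commutes with $\theta h\theta^{-1}$. Since $\theta\in\Lambda$, the image of $G$ in $\Gamma_K/\Lambda$ is abelian. Hence $G\subset\Lambda$.

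Let $\Gamma$ act on $M$ by $C^1$ diffeomorphisms, and choose an interior point in each of the finitely many components of $M$. By Corollary \ref{mult}(2), some conjugate $\zeta_wG\zeta_w^{-1}$ fixes all these points. It acts trivially on their tangent spaces, because finitely generated linear groups are residually finite (Malcev's theorem) while $G$ is infinite and simple. By Thurston's theorem it acts trivially on the interior of $M$, and so on $M$. $\Box$

\medskip

The second threshold separates finite from infinite smoothness. Here the group must have different actions for different values of $k$, and the obstruction is of another kind. It follows the last example of \cite{Ga}, where the digits of a random angle are read from an orbit. We combine this with the classical fact that a very smooth function has a short approximate description (\cite{KT}).

\begin{theorem}\label{infty}
There is a finitely generated group which embeds in $\Diff^k_c(\R)$ for every finite $k$, and has no faithful $C^\infty$ action on any compact manifold.
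\end{theorem}

{\em Proof. Step 1: a wandering interval.} We use a ping-pong argument as in \cite{BBKMZ}. Take smooth diffeomorphisms $f_0,f_1$ of $\R$ which move exactly the points of $(0,6)$ and $(3,9)$ respectively, with $f_0(1)>5$ and $f_1(8)<4$. Put $F=\langle f_0,f_1\rangle$, $B=(4,5)$ and
$$Y(f_0)=(5,6),\quad Y(f_0^{-1})=(0,1),\quad Y(f_1)=(3,4),\quad Y(f_1^{-1})=(8,9).$$
Each of the four letters $f=f_i^{\pm1}$ either fixes or moves all the points of each of these five intervals. If $f$ moves $x$ and $x\notin Y(f^{-1})$, then $f(x)\in Y(f)$.

Call a reduced word {\em active} if each of its letters, applied in turn, moves the points of the current image of $B$. By induction, a nonempty active word sends $B$ into $Y(f)$, where $f$ is the letter applied last. Every element of $F$ agrees on $B$ with an active word, possibly empty. Indeed, a further letter either fixes the current image pointwise, or cancels the last letter, or gives a longer active word. Therefore
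\begin{equation}\label{wander}
g\in F,\quad gB\cap B\neq\emptyset\quad\Longrightarrow\quad g|_B=\id .
\end{equation}
For a binary string $w=w_1\dots w_m$ put $f(w)=f_{w_1}\cdots f_{w_m}$. Both $f_0$ and $f_1$ map $(3,6)$ into itself, with images in $Y(f_0)$ and $Y(f_1)$. So the intervals $f(w)B$, for all strings $w$, are pairwise disjoint.

\medskip
{\em Step 2: the group.} We flatten the affine group at the ends of an interval, by the method of Muller and Tsuboi (see \cite{Ts}). Let $[x_-,x_+]\subset B$. Let $\psi:(x_-,x_+)\to\R$ be a smooth diffeomorphism equal to $\pm\exp(\exp(1/|x-x_\pm|))$ near $x_\pm$. The vector fields $1/\psi'$ and $\psi/\psi'$ are flat at $x_\pm$, so they extend smoothly by zero. Let $\alpha^t$ be the flow of the first, and let $u$ be the time $\log\lambda$ map of the second, where $\lambda>1$ is transcendental. In the coordinate $\psi$ these are translations and a dilation. Thus $u\alpha^tu^{-1}=\alpha^{\lambda t}$, and $\langle\alpha^1,u\rangle$ is the wreath product $\Z\wr\Z$ with its standard generators.

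Take a sequence $\beta$ satisfying (\ref{random}), and index its digits $\beta_w$ by the binary strings, ordered by length and then lexicographically. On $f(w)B$ let $T$ be
$$f(w)\,u^{-|w|}\alpha^{\beta_w}u^{|w|}\,f(w)^{-1}=f(w)\,\alpha^{\beta_w\lambda^{-|w|}}f(w)^{-1},$$
and let $T$ be the identity elsewhere. Put $\Gamma_\lambda=\langle f_0,f_1,\alpha^1,u,T\rangle$.

The isomorphism type of $\Gamma_\lambda$ does not depend on $\lambda$. By (\ref{wander}), the orbit ${\cal O}$ of $B$ under $F$ consists of disjoint intervals, and $F$ identifies each of them with $B$ in a unique way. So $(\Z\wr\Z)^{\cal O}\rtimes F$ acts on $\R$. This action is faithful: an element of $F$ which preserves each interval of ${\cal O}$ and fixes the complement of their union is trivial, by (\ref{wander}). The five generators of $\Gamma_\lambda$ are the images of five elements of this abstract group which do not depend on $\lambda$.

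Fix an integer $k\geq1$. Differentiating in $t$ and using the chain rule, we find
$$\|f(w)\alpha^tf(w)^{-1}-\id\|_k\leq e^{C_k(|w|+1)}|t|\qquad(|t|\leq1),$$
with $C_k$ independent of $\lambda$. If $\lambda>2e^{C_k}$, the sum over $w$ which defines $T-\id$ converges in $C^k$. As in Lemma \ref{store}, $T$ is then a $C^k$ diffeomorphism. So our group embeds in $\Diff^k_c(\R)$ for every $k$.

\medskip
{\em Step 3: reading the sequence.} The map $T_w=u^{|w|}f(w)^{-1}Tf(w)u^{-|w|}$ agrees with $\alpha^{\beta_w}$ on $B$. Since $u$ is supported in $B$,
\begin{equation}\label{read}
[T_w,u]=[\alpha^1,u]^{\beta_w}.
\end{equation}
The left side is a word of length at most $8|w|+4$ which is computable from $w$. Also $[\alpha^1,u]\neq\id$.

Suppose that $\rho$ is a faithful smooth action on $M\subset\R^D$, and choose $y$ moved by $[\alpha^1,u]$. Extend the images of the generators and of their inverses to ten smooth compactly supported maps $\R^D\to\R^D$. Let $R\geq2$ be a common Lipschitz constant. If $y$ and the ten maps are known up to a uniform error $\eta$, then the image of $y$ under a word of length $l$ is known up to $2\eta R^l$. By (\ref{read}), accuracy $\eta=e^{-Cm}$ is enough to decide, for each $|w|\leq m$, whether $[T_w,u]$ sends $y$ to $y$ or to $[\alpha^1,u]\cdot y$. This determines $\beta_w$.

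For any integer $k\geq1$, the ten maps are approximated within $\eta$ by their Taylor polynomials of degree less than $k$ on a dyadic grid of mesh comparable to $\eta^{1/k}$. The coefficients can be rounded to $O(\log(1/\eta))$ binary digits. We form a program from these data, the number $m$, a rational approximation of $y$ and a rational threshold for the decision. It has length
$$O_k\big(\eta^{-D/k}\log(1/\eta)\big)=O_k\big(m\,e^{CDm/k}\big),$$
and it prints the first $2^{m+1}-1$ digits of $\beta$. The constant $C$ does not depend on $k$. For a large fixed $k$ the length is $o(2^m)$, which contradicts (\ref{random}). $\Box$

\medskip

We can now collect the results.

\begin{theorem}\label{main}
Let ${\cal R}$ be a nonempty initial segment of $\{0\}\cup[1,\infty]$. There is a finitely generated group $\Gamma$ with the following properties.

(1) If $s\in{\cal R}$, then $\Gamma$ embeds in $\Diff^s_c(N)_0$ for every smooth manifold $N$ of positive dimension.

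(2) If $s\in[1,\infty]\setminus{\cal R}$, then $\Gamma$ does not embed in $\Diff^s(M)$ for any compact manifold $M$.
\end{theorem}

{\em Proof.} Choose $\Gamma$ as follows.
\begin{center}
\begin{tabular}{l|l}
${\cal R}$ & $\Gamma$\\ \hline
$\{0\}$ & the group of Theorem \ref{zero}\\
$\{0\}\cup[1,r]$, $1\leq r<\infty$ & $\Gamma_r^+$\\
$\{0\}\cup[1,r)$, $1<r<\infty$ & $\Gamma_r^-$\\
$\{0\}\cup[1,\infty)$ & the group of Theorem \ref{infty}\\
$\{0\}\cup[1,\infty]$ & $\Z$
\end{tabular}
\end{center}
Property (2) is given by Theorems \ref{finite}, \ref{zero} and \ref{infty}.

If $s\in{\cal R}$, then $\Gamma$ embeds in $\Diff^s_c(\R)$, by Proposition \ref{exists} and the last two theorems. Since it is finitely generated, we may suppose after an affine conjugation that it is supported in $(1,2)$. The formula $x\mapsto g(|x|)\,x/|x|$ then defines a faithful $C^s$ action on any Euclidean space of positive dimension, supported in a shell. Each of these maps is isotopic to the identity, by linear interpolation between $g$ and $\id$. A chart carries the action to $N$. $\Box$

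\begin{corollary}
Let $r<s$ belong to $\{0\}\cup[1,\infty]$, and let $N,N'$ be any smooth manifolds of positive dimension. Then $\Diff^r_c(N)_0$ has a finitely generated subgroup which does not embed in $\Diff^s_c(N')$.
\end{corollary}

{\em Proof.} A finitely generated subgroup of $\Diff^s_c(N')$ is the identity outside a compact set, so it acts faithfully on a compact manifold, possibly with boundary. Apply Theorem \ref{main} to the initial segment whose largest element is $r$. $\Box$

\begin{remark}
Compactness cannot be dropped in Theorem \ref{main}(2). Every finitely generated group is a quotient of the fundamental group of a closed surface. It therefore acts faithfully and analytically, by deck transformations, on a covering of that surface.
\end{remark}

\end{document}
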